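# Exact Thermodynamics and Mott Gap of the Hubbard Chain with 1/sinh-Hopping

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Hubbard chain whose hopping amplitudes fall off like $\sinh\kappa/\sinh\kappa r$. For all $\kappa>0$, $U>0$ and all temperatures we prove that its pressure is given by thermodynamic Bethe Ansatz equations, and that these have a unique solution. Neither integrability nor a string hypothesis is assumed. The zero-temperature limit gives the zero-field ground state energy at every filling and confirms the prediction of Bares and Gebhard. The charge gap at half filling is the minimum of a positive integral, so it is open for every $U>0$. We find its weak-coupling form, including the prefactor.

---

The one-dimensional Hubbard model is the standard test case for theories of the Mott transition. For nearest-neighbor hopping, Lieb and Wu [1] obtained its ground state from the Bethe Ansatz. Takahashi [2] derived its thermodynamics from the string hypothesis, and finite systems of equations were found later [3,4]. For couplings of infinite range the wave functions are plane waves only at large separations. One then relies on Sutherland's Asymptotic Bethe Ansatz [5], which postulates that the phase shifts of the dilute gas remain valid at finite density.

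Bares and Gebhard [6] applied this method to a chain with $1/\sinh$-hopping, which connects the nearest-neighbor model to the $1/r$-Hubbard model [7]. They solved the two-electron problem, assumed integrability, and predicted the ground state energy and a charge gap opening at $U=0^+$. A Yangian symmetry [8] and a further conserved current [9] have been found since. To our knowledge the predictions have remained unproved. Integrability alone would not prove them, because one must also control the dense system and identify its ground state. The Perron–Frobenius argument used for nearest neighbors [1] does not apply to this hopping.

In this article we prove the predictions for the energy and the gap, and we extend the solution to all temperatures and magnetic fields.

The Hamiltonian is
$$
\hat H=\sum_{l\ne m,\sigma}t(l-m)\,\hat c^+_{l\sigma}\hat c_{m\sigma}+U\sum_l\hat n_{l\uparrow}\hat n_{l\downarrow},\qquad t(r)=-iJh(r),\quad h(x)=\frac{\kappa}{\sinh\kappa x},\tag{1}
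$$
with $J=\sinh\kappa/\kappa$ and $U>0$. We have gauged away the factor $(-1)^r$ of Ref. [6], which shifts momenta by $\pi$. With $g=2\sinh\kappa$, the dispersion and the rapidity are
$$
\epsilon(k)=-\frac g2\sum_{m\in\mathbb Z}\cot\frac{k-i(2m+1)\kappa}{2},\qquad u(k)=\frac{\epsilon'(k)}{U}-\frac{\epsilon(k)}{g},\tag{2}
$$
where the terms $m$ and $-m-1$ are summed together.

Equation (2) gives $\epsilon(k+2i\kappa)=\epsilon(k)+ig$ and $u(k+2i\kappa)=u(k)-i$. Hence $\epsilon'$ and $u'$ are elliptic with periods $2\pi$ and $2i\kappa$, and have a double and a triple pole at $i\kappa$, respectively. Two zeros of $u'$ lie on the real axis. The third lies on the line $\mathrm{Im}\,k=\kappa$, where $u+i/2$ is real and tends to $+\infty$ at the pole. So the real axis covers an interval $I=[v_-,v_+]$ twice, and that line covers a half-line $\ell=[u_0,\infty)-i/2$ twice.

By the argument principle, $u$ maps the strip $0<\mathrm{Im}\,k<\kappa$ (mod $2\pi$) conformally onto $\mathbb C\setminus(I\cup\ell)$. We call the inverse $k_+(u)$, and $k_-(u)=\overline{k_+(\bar u)}$ is the inverse in the lower strip. On $I$ the boundary values $k_{\rm in}=k_+(v+i0)$ and $k_{\rm out}=k_+(v-i0)$ have $u'>0$ and $u'<0$, respectively. Define
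$$
D(v)=\epsilon(k_{\rm out})-\epsilon(k_{\rm in}),\qquad D_\ell(v)=\epsilon\big(k_+(v-\tfrac i2-i0)\big)-\epsilon\big(k_+(v-\tfrac i2+i0)\big),
$$
for $v\in I$ and $v\ge u_0$, and set $D=0$ outside $I$.

Both functions are positive away from the endpoints. The two zeros of $\epsilon'$ are real and simple, so distinct real momenta with equal $\epsilon$ have $\epsilon'$ of opposite signs, and hence different $u$. Thus $D$ has a fixed sign, and $\int D\,dv=\int\epsilon'^2dk/U>0$. On the line $\mathrm{Im}\,k=\kappa$ we have $\epsilon'>0$. The upper side of $\ell$ is the branch on which $u$ decreases, and this branch comes first in $0<\mathrm{Re}\,k<2\pi$. Thus $D_\ell>0$.

Let $P$ be the pressure at inverse temperature $\beta$ and chemical potentials $\mu_{\uparrow,\downarrow}=\mu\pm B$, and put $z_\sigma=e^{\beta\mu_\sigma}$. The map $\hat c\to\hat c^+$ gives $P(\mu,B)=P(U-\mu,-B)+2\mu-U$. By this, spin reversal and continuity, it suffices to treat $\mu<U/2$ and $B>0$. Then
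$$
\gamma=z_\downarrow/z_\uparrow<1,\qquad \delta=z_\uparrow z_\downarrow e^{-\beta U}<1 .
$$
We use the positive kernels
$$
s(x)=\frac1{2\cosh\pi x},\qquad K_n(x)=\frac{n}{2\pi(x^2+n^2/4)},\qquad R=s*K_1 ,\tag{3}
$$
with $\int s=\int R=1/2$. For a real continuous function $f$ on $\mathbb R$ supported in $I$, consider
$$
\ln(e^{y_n}-1)=s*(y_{n-1}+y_{n+1})\quad(n\ge1),\qquad y_0=-f,\tag{4}
$$
with $y_n+n\ln\gamma$ uniformly bounded. We show below that (4) has exactly one solution, and we define
$$
\ln\tau[f,\gamma]=s*y_1+R*f+\tfrac12\ln\gamma .\tag{5}
$$
Our results hold for all $\kappa>0$ and $U>0$. All momentum integrals run over one period.

**(A)** *For every $\beta>0$, $\mu<U/2$ and $B>0$, the equations*
$$
w(k)=z_\uparrow e^{-\beta\epsilon(k)}\frac{\tau_s(u(k))}{\tau_c(u(k))},\qquad f=\ln\frac{1+w(k_{\rm in})}{1+w(k_{\rm out})},\qquad \tau_s=\tau[f,\gamma],\quad\tau_c=\tau[f-\beta D,\delta]\tag{6}
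$$
*have exactly one continuous positive solution $w$, and*
$$
\beta P=\int\frac{dk}{2\pi}\,\ln\big[(1+w(k))\,\tau_c(u(k))\big].\tag{7}
$$

**(B)** *For $\mu\le U/2$, the lowest eigenvalue of $\hat H-\mu\hat N$ per site tends to $\Omega(\mu)=\int\frac{dk}{2\pi}\min(\chi(k),0)$, where $\chi$ is the unique continuous solution of*
$$
\chi(k)=\epsilon(k)-\mu+\int_{\chi(k')<0}dk'\,u'(k')\,R(u(k)-u(k'))\,\chi(k').\tag{8}
$$
*The energy at any filling follows by Legendre transformation. At half filling it is*
$$
e_0=\int\frac{dk}{2\pi}\,\epsilon_c(k),\qquad\epsilon_c(k)=\epsilon(k)-(R*D)(u(k)).\tag{9}
$$

**(C)** *The jump of the chemical potential at half filling is $\Delta\mu=U-2\max\epsilon_c=2\min_{v\in I}\Gamma(v)>0$, where*
$$
\Gamma(v)=\int_{\mathbb R\setminus I}dv'\,\frac{|\mathrm{Im}\,\epsilon(k_+(v'))|}{|\sinh\pi(v'-v)|}+\int_{u_0}^\infty dv'\,\frac{D_\ell(v')}{2\cosh\pi(v'-v)} .\tag{10}
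$$
*With the Fermi velocities $c_1=-\epsilon'(0)$ and $c_2=\epsilon'(\pi)$, one has for $U\to0$ at fixed $\kappa$*
$$
\Delta\mu=\frac4\pi\,\frac{\sqrt{2Uc_1c_2}}{|\epsilon'''(0)\epsilon'''(\pi)|^{1/4}}\,\exp\Big[-\frac{\pi(c_1+c_2)}{2U}\Big]\,(1+o(1)).\tag{11}
$$

Up to a constant, $u=2H(k)/U$ with the function $H(k)$ of Ref. [6]; this follows from the identity preceding (16). Thus (8) is the zero-field pseudo particle equation of Ref. [6] with the spin part eliminated, and (9) and $U-2\max\epsilon_c$ are the energy and gap predicted there.

The proof has four parts. Exact eigenfunctions give all coefficients of the fugacity expansion, Eqs. (12)–(20). We then show that $P$ and the solution of (6) are analytic. Next we match them at small fugacity, Eqs. (23)–(27). Finally we let $\beta\to\infty$.

We begin with the eigenfunctions for $n$ electrons on the infinite chain. As in Inozemtsev's solution of the spin chain [10], they are built from a Calogero–Sutherland problem. Here that problem carries spin:
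$$
\mathcal L=\sum_j\partial_j^2-4\sum_{j<l}\Pi_{jl}\,h(x_j-x_l)^2,\qquad\Pi_{jl}=\tfrac12(1-P_{jl}),\tag{12}
$$
where $P_{jl}$ exchanges two spins. Consider functions $\Psi=e^{\lambda\cdot x}\Phi(x)$ with values in $(\mathbb C^2)^{\otimes n}$, where $\Phi$ is a Laurent polynomial in the $e^{2\kappa(x_j-x_l)}$ divided by $V=\prod_{j<l}(1-e^{2\kappa(x_j-x_l)})$. For each pair, expand $\Psi=\Psi_{-1}/t+\Psi_0+\dots$ in $t=x_j-x_l$ at fixed $x_j+x_l$. We call $\Psi$ admissible if
$$
\Pi_{jl}\Psi_{-1}=\Psi_{-1},\qquad\Pi_{jl}\Psi_0=0\tag{13}
$$
for all pairs.

The operator $\mathcal L$ preserves admissibility. Write the potential of the other pairs as $W_0+W_1t+\dots$. Then $W_0$ commutes and $W_1$ anticommutes with $P_{jl}$. By (13), the $t^{-3}$ and $t^{-2}$ terms of $\mathcal L\Psi$ cancel, and the $t^{-1}$ term is a singlet. The singlet part of the $t^0$ term is proportional to $\Pi_{jl}W_1\Pi_{jl}\Psi_{-1}=0$.

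Fix $n=N+M$ and $A=|{\uparrow}^N{\downarrow}^M\rangle$. We call $j\le N$ up labels and $l>N$ down labels. A chamber is an ordering of well separated coordinates. The function $e^{\lambda\cdot x}VA$ is admissible. The admissible functions that grow no faster than it in every chamber form a finite-dimensional space invariant under $\mathcal L$.

For $x_1\ll\dots\ll x_n$ these functions expand in terms $e^{(\lambda-\nu)\cdot x}$, with $\nu$ in the set $Q$ of nonnegative integer combinations of the vectors $2\kappa(e_{j+1}-e_j)$. The operator $\mathcal L$ acts triangularly, with diagonal entries $(\lambda-\nu)^2$. Following Ref. [11], we apply to $e^{\lambda\cdot x}VA$ the finitely many factors $[\mathcal L-(\lambda-\nu)^2]/[\lambda^2-(\lambda-\nu)^2]$ with $\nu\ne0$. This gives an admissible eigenfunction with eigenvalue $\lambda^2$. Its $\Phi$ is rational in $\lambda$ and tends to $A$ in this chamber.

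In any chamber, a leading exponent of an eigenfunction must satisfy $(\lambda-\nu)^2=\lambda^2$. For generic $\lambda$ this forces $\nu=0$. Hence $\Phi$ is bounded away from the diagonals and is determined by its limit in any one chamber. The recursion for its expansion coefficients also gives $\Phi-A=O(1/|\lambda|)$ along generic rays.

Put $\lambda_j=-2i\kappa u_j$. If only $x_j$ and $x_l$ stay close, $\Phi$ tends to an affine function of $\coth\kappa t$. Condition (13) then shows that moving $x_j$ to the right of $x_l$ multiplies the chamber limit by
$$
\frac{u_j-u_l+iP_{jl}}{u_j-u_l+i}.\tag{14}
$$
Every chamber can be reached by first permuting labels of equal type, which leaves $A$ unchanged, and then moving up labels to the right across down labels. So the chamber limits have poles only at $u_j-u_l=-i$ with $j\le N<l$.

The same is true of $\Phi$ itself. Any other pole would lie on a hyperplane $(\lambda-\nu_0)^2=\lambda^2$. At a generic point of it, the leading polar coefficient would be a nonzero bounded eigenfunction with zero limit in all chambers. Its leading exponent would be $\lambda-\nu_0$ both in the first chamber and in the opposite one. Then $\nu_0\in Q\cap(-Q)=\{0\}$, a contradiction.

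We now pass to the lattice. For $|\mathrm{Im}\,k_j|<\kappa$ put $u_j=u(k_j)$, $\phi_k(x)=\sum_{y\in\mathbb Z}e^{iky}h(x-y)$, and
$$
\mathcal F(x)=\sum_{\sigma\in S_n}\mathrm{sgn}(\sigma)\,\sigma\big[\phi_{k_1}(x_1)\cdots\phi_{k_n}(x_n)\,\Phi(x)\big],\tag{15}
$$
where $\sigma$ permutes positions and spins together. The poles at $x_j=x_l$ cancel in pairs because their residues are singlets. Only simple poles at integer $x_j$ (mod $i\pi/\kappa$) remain. Let $\psi(a)$ be the $n$-fold residue of $\mathcal F$ at $a\in\mathbb Z^n$. We claim that $\hat H\psi=\mathcal E\psi$ with $\mathcal E=\sum_j\epsilon(k_j)$.

In each variable $\mathcal F$ is antiperiodic under $i\pi/\kappa$ and grows at an exponential rate below $\kappa$. It therefore equals $\sum_yh(x_j-y)\,\mathrm{Res}_y\mathcal F$. Taking the constant term at $x_j=a_j$, we see that the kinetic energy $\hat T$ acts as a derivative:
$$
(\hat T\psi)(a)=-iJ\sum_j\partial_{t_j}\big[t_1\cdots t_n\,\mathcal F(a+t)\big]_{t=0}.
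$$
We have $t\phi_k(t)=1+\omega t+(\hat\omega-\kappa^2/6)t^2+\dots$, with $\omega=i\epsilon/J$ and $\hat\omega=\sum_{r\ne0}h'(r)e^{-ikr}$. For $r\neq0$, the addition theorem for $\coth$ gives $\sum_{y\ne0,r}h(y)h(r-y)=2\kappa rh(r)+2h'(r)$. This says that $2\hat\omega-\omega^2=2\kappa\epsilon'/J+\text{const}$, and so
$$
\partial_t\ln[t\phi_k(t)]=\omega(k)+t\,[\,2\kappa\epsilon'(k)/J+\text{const}\,]+O(t^2).\tag{16}
$$
Since $\Phi$ is translation invariant, the derivatives act only on the factors $t\phi_k$. The terms $\omega$ in (16) give $\mathcal E\psi$. The remainder vanishes for an electron alone on its site. With three electrons on one site, $\psi$ and $\hat T\psi$ both vanish by antisymmetry.

For a doubly occupied site, group the terms of (15) that differ by exchanging the two electrons. Let these carry $k_1,k_2$, and let $\varrho$ be the residue of $\Phi$ in $t_1-t_2$. By (13), up to a common factor, the pair contributes
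$$
[\omega(k_1)-\omega(k_2)-\lambda_1+\lambda_2]\,\varrho\quad\text{to }\psi,\qquad-2i\kappa[\epsilon'(k_1)-\epsilon'(k_2)]\,\varrho\quad\text{to }(\hat T-\mathcal E)\psi .
$$
By (2), $U(\omega-\lambda)=2i\kappa\epsilon'$. So the second term is $-U$ times the first. This holds for each doubly occupied site separately, which proves the claim.

We also need the behavior of $\Phi$ when the electrons split into two clusters. Fix an ordering of the coordinates, with gaps $\Delta_i$, and put $\xi_i=e^{-2\kappa\Delta_i}$. For a given spin component, let $d_i$ be the number of up spins minus the number of up labels to the right of gap $i$. At $\xi_i=0$, each part of $\Phi$ with fixed $d_i$ is an eigenfunction for two decoupled clusters, so one chamber limit determines it. A crossing (14) of an up label over a down label never raises any $d_i$. It keeps all of them zero only through the transmission amplitude $Y_{jl}=(u_j-u_l)/(u_j-u_l+i)$. Two facts follow.

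(i) The numerator of a component with $d_i>0$ is divisible by $\xi_i$.

(ii) At $\xi_i=0$, the part with $d_i=0$ equals $\Phi_{\rm left}\otimes\Phi_{\rm right}\prod Y_{jl}$. The product runs over up labels $j$ on the right and down labels $l$ on the left. To see this, compare both sides in the chamber where up labels precede down labels within each cluster.

We next compute the trace $Z_{N,M}$ of $e^{-\beta\hat H}$ for $N$ up and $M$ down electrons on a ring of $L$ sites with periodized hopping. Here $n$ is fixed, $L\to\infty$, and $U$ is small depending on $n$. Contour integrals will replace strings, as in a recent propagator formula for the nearest-neighbor chain [12].

Multiply the hopping of the up electrons by $e^{\alpha r}$, with $0<\alpha\le\kappa/(2n)$. In the path expansion of the trace this affects only paths that wind around the ring. It therefore changes $Z_{N,M}$ by $O(e^{-cL})$ for some $c>0$.

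Take $k_j=p_j+i\alpha$ for up labels and $k_l=p_l$ for down labels, with all $p$ in a thin strip around the real axis. The elliptic function $\epsilon'$ has order two and already takes its real-axis values twice on that axis. So $|\epsilon'(k_j)-\epsilon'(k_l)|$ is bounded below, and $|u_j-u_l|\ge c/U$. The coefficients of $\Phi-A$ have negative degree in $u$ and poles only at $u_j-u_l=-i$. They are therefore $O(U)$, uniformly in $p$.

The residue defining $\psi$ is an integral over small circles of distinct radii, which we average over all assignments of the radii. Let $\hat\Phi(a)$ be this integral of $\Phi(a+t)\prod_j\phi_{k_j}(t_j)\,dt_j/2\pi i$. The eigenfunction of the modified chain is then
$$
\psi_\alpha(a)=\sum_\sigma\mathrm{sgn}(\sigma)\,\sigma\big[e^{ip\cdot a}\,\Theta(a)\big],\tag{17}
$$
where each component of $\Theta$ is that of $\hat\Phi$ times $\exp(\alpha\sum_id_i\Delta_i)$. By (i), $\Theta=A+O(U)$ uniformly in $a$, and components with $d_i\ne0$ are exponentially small in $\Delta_i$. Now impose
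$$
e^{ip_jL}\prod_{l>N}Y_{jl}=1,\qquad e^{ip_lL}=\prod_{j\le N}Y_{jl}.\tag{18}
$$
By (ii), $\psi_\alpha$ then changes only by $O(e^{-cL})$ when a left cluster is translated by $L$ and becomes a right cluster, provided both gaps exceed $L/(3n)$.

Define a function on the ring by cutting each configuration at its largest gap, which is at least $L/n$. Hops longer than $L/(3n)$ are exponentially weak, and shorter hops leave that gap long enough. So this function solves the ring eigenvalue equation up to $O(e^{-cL})$.

These approximate eigenvectors form a well conditioned basis. Since $\ln Y_{jl}=O(U)$, the logarithms of (18) have, by contraction, a unique solution $p=p^0+O(U/L)$ for each $p^0\in(2\pi\mathbb Z/L)^n$. It extends analytically in $p^0$ to a fixed strip, with $p-p^0$ periodic. Take the $p^0$ distinct and ordered within each spin. Then (17) is the Slater determinant with momenta $p^0$, except that $A$ is replaced by $A+b(p^0,a)$. Here $b=O(U)$ is periodic and analytic in $p^0$.

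Expand $b=\sum_{m\in\mathbb Z^n}b_m(a)e^{im\cdot p^0}$. Analyticity gives $\sum_m\sup_a|b_m(a)|=O(U)$. Each term acts as a discrete Fourier transform followed by a shift and a bounded multiplier. Hence the matrix of normalized vectors differs from the unitary Slater matrix by $O(U)$ in norm, uniformly in $L$. For small $U$ it has a bounded inverse, and in this basis the Hamiltonian is diagonal up to $O(e^{-cL})$. Therefore
$$
Z_{N,M}=\sum_{p^0}e^{-\beta\mathcal E}+O(e^{-cL}).
$$

We sum this with the tree expansion of Ref. [13]. The identity $\prod(1+x)=\exp\sum\sum_m(-1)^{m-1}x^m/m$ removes the restriction to distinct $p^0$. It produces roots with multiplicities $m_j$ and weights $(-1)^{m_j-1}(z_\sigma e^{-\beta\epsilon})^{m_j}/m_j$. By analyticity the sums over $p^0$ become integrals with exponentially small error. We then change variables from $Lp^0$ to $k$. In terms of the rapidities, the Jacobian matrix is diagonal plus a weighted graph Laplacian.

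By the matrix-tree theorem its determinant is a sum over rooted forests. A root carries $L\,dk/2\pi$. A vertex $j$ with parent $l$ of opposite spin carries $m_l\,\mathcal K(u_\uparrow-u_\downarrow)\,u'(k_j)\,dk_j$, where
$$
\mathcal K(x)=\frac1{2\pi i}\Big(\frac1x-\frac1{x+i}\Big).
$$
Forests exponentiate to trees. Summing the trees and multiplicities gives, order by order in $z_\uparrow,z_\downarrow$,
$$
\begin{aligned}\ln\mathfrak a(k)&=\ln z_\uparrow-\beta\epsilon(k)+\int dk'\,u'(k')\,\mathcal K(u(k)-u(k'))\ln(1+\mathfrak b(k')),\\ \ln\mathfrak b(k')&=\ln z_\downarrow-\beta\epsilon(k')+\int_Cdk\,u'(k)\,\mathcal K(u(k)-u(k'))\ln(1+\mathfrak a(k)),\end{aligned}\tag{19}
$$
$$
\beta P=\int_C\frac{dk}{2\pi}\ln(1+\mathfrak a)+\int\frac{dk'}{2\pi}\ln(1+\mathfrak b).\tag{20}
$$
Here $k'$ is real and $C$ is the line $\mathrm{Im}\,k=\alpha$. We may move $C$ to any horizontal line in the strip above the compact set $k_+(I-i)$, which lies below $\mathrm{Im}\,k=\alpha$ for small $U$. With this choice, $u(C)$ encircles $I$ and $I-i$ clockwise, and every coefficient of (20) is analytic for all $U>0$.

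The true fugacity series converges, and its coefficients are also analytic in $U$. In the Feynman–Kac representation the system is a gas of loops $\omega$. A loop of duration $j\beta$ has total absolute weight at most $|z_\sigma|^je^{j\beta\sum_r|t(r)|}/j$ per starting site. Two loops interact through a factor $1+\zeta=e^{-UT}$, where $T$ is the time they spend on common sites with opposite spins.

Theorem 1 of Ref. [14] states that the cluster expansion converges if $|1+\zeta|\le1$ and $\int d|\nu|(\omega')\,|\zeta(\omega,\omega')|\,e^{a(\omega')}\le a(\omega)$, where $\nu$ is the loop measure. The logarithm of the partition function is then bounded by $\int d|\nu|\,e^a$. Take $a=j$. For $\mathrm{Re}\,U\ge0$ the left side of the criterion is at most $j\beta|U|\sum_{\sigma,j'}(|z_\sigma|e^{1+\beta\sum|t|})^{j'}$. So the criterion holds for small fugacities, uniformly in $L$ and locally uniformly in $U$. By Vitali's theorem and continuation of each coefficient in $U$, Eqs. (19) and (20) give $P$ at small fugacity for all $U>0$.

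We now show that $P$ is real analytic in $(\mu,B)$ everywhere. We use a block expansion in the spirit of Ref. [15]; see Ref. [16] for long-range spin chains. Divide an open chain into blocks of length $b$, with partition function $Z_b$, and expand in the hops between different blocks. Each hop has weight $|t|\,d\tau$, with imaginary time $\tau\in(0,\beta)$. The total weight of the hops across one bond is finite. Each block contributes $Z_b$ times a time-ordered expectation $G$ of Fermi operators. Hölder's inequality gives $|G|\le1$, and $G$ vanishes for an odd number of operators.

If a block is linked only to its neighbors, by operators $O_L$ and $O_R$, write
$$
G(O_L,O_R)=\pm G(O_L)G(O_R)+G^c(O_L,O_R).
$$
Let $\eta_b$ be the weighted sum of $|G^c|$ over all $O_L,O_R$. We claim that $\eta_b\to0$ as $b\to\infty$. By dominated convergence it suffices to consider fixed times and fixed distances from the two ends.

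Multiply all times by a complex number. Then $G^c$ is holomorphic and bounded by $2$ in a strip. The strip has real times on one edge and the given times in its interior, so it suffices to treat real times. There the Lieb–Robinson bound reduces the claim to the vanishing of the connected equal-time correlation of a local operator $O$ at the left end and a bounded local operator $O_b$ at the right end.

We use the following theorem [17]. A spin chain with $\sup_x\sum_{X\ni x}e^{\lambda|X|}\|h_X\|<\infty$ for some $\lambda>0$, and with bounded surface energy, has exactly one KMS state at each temperature. It applies to the half-infinite chain (1) after a Jordan–Wigner transformation.

Let $O_b$ be even, with $1\le O_b\le2$. It commutes asymptotically with the evolved operators at the left end. So every limit point of $\langle O_b\,\cdot\,\rangle/\langle O_b\rangle$ is a KMS state of the half-infinite chain. Uniqueness gives the claim for even operators. For odd $O$ and $O_b$, apply the even case to two independent copies of the chain, with operators $O^{(1)}O^{(2)}$ and $O_b^{(1)}O_b^{(2)}$. This gives $\langle OO_b\rangle^2\to0$.

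Call a block bad if it carries $G^c$, or if a hop between non-adjacent blocks touches or crosses it. Every other block splits into two even factors, so the expansion factorizes, including its signs. A boundary between two good blocks gives $Z_{2b}/Z_b^2$, which is bounded above and below uniformly in $b$.

A maximal run of $d$ bad blocks has weight at most $[\text{const}\cdot\max(\eta_b,e^{-\kappa b})^{1/6}]^d$. Indeed, at least half of its factors $G^c$ are mutually non-adjacent, and each of these gives $\eta_b$. The hops covering $d'\ge3$ given blocks have total weight $O(e^{-\kappa bd'/3})$.

For large $b$ the runs thus form a hard-core gas with a convergent cluster expansion [14]. At fixed $b$ these bounds persist for $(\mu,B)$ in a small complex neighborhood. Vitali's theorem then shows that $P$ is analytic.

We turn to the equations (4) and (6); related equations for the XXZ chain are studied in Ref. [18]. For constant $y_0$, Eq. (4) is solved by
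$$
y_n=2\ln\frac{\sinh(n+\theta)c}{\sinh c},\qquad c=-\tfrac12\ln\gamma,\quad\theta>0,
$$
and $y_0$ takes every real value as $\theta$ varies. The map $y_n\mapsto\ln(1+e^{s*(y_{n-1}+y_{n+1})})$ is increasing. Monotone iteration between two constant solutions therefore gives a solution for each $f$.

For the difference of two solutions, possibly with different $f$, the sup norms $\rho_n$ obey $2\rho_n\le\rho_{n-1}+\rho_{n+1}$. A bounded convex sequence cannot increase. Hence the solution is unique, and
$$
\|y_1[f]-y_1[f']\|\le\|f-f'\|.\tag{21}
$$

Put $x_n=y_n+n\ln\gamma$ and $l_n=-\ln(1-e^{-y_n})$. Then (4) reads $x_n-s*(x_{n-1}+x_{n+1})=l_n$. The Green function of the left side is the positive measure
$$
K_{nm}=\sum_{j=1}^{\min(n,m)}\big(K_{|n-m|+2j-2}+K_{|n-m|+2j}\big),
$$
of mass $2\min(n,m)$, where $K_0$ is the Dirac measure. So (4) and (5) are equivalent to
$$
x_n=-K_n*f+\sum_mK_{nm}*l_m,\qquad\ln\tau=\sum_mK_m*l_m .\tag{22}
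$$

The linearization of (22) on bounded sequences is $1+K\mathsf D$, where $\mathsf D_n=1/(e^{y_n}-1)$ is positive and exponentially small in $n$. To solve $(1+K\mathsf D)(j+e)=j$ we need
$$
(1+\mathsf D_n)e_n-s*(e_{n-1}+e_{n+1})=-\mathsf D_nj_n,\qquad e_0=0 .
$$
The Neumann series for $e$ is dominated by $K\mathsf D|j|$, and the convexity argument gives uniqueness. By the implicit function theorem, $y_1$ is analytic in $(f,\gamma)$.

Let $y_n$ and $y_n'$ belong to $\tau_s$ and $\tau_c$. By (5), the first equation of (6) is
$$
\ln w=\beta(U/2-\epsilon_c)+X(u),\qquad X=s*(y_1-y_1').
$$
This is a fixed point problem for a continuous function $X$ on $I$. Since $w(k_{\rm in})/w(k_{\rm out})=e^{\beta D}$, we have $0\le\partial f/\partial X\le\tanh(\beta\max D/4)$. By (21) and $\int s=1/2$, the map is a contraction. So (6) has exactly one solution, and (7) is analytic on the connected region $\mu<U/2$, $B>0$.

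To finish the proof of (A), it remains to identify (7) with (20) for small $z_\uparrow$ and $\gamma$. Write
$$
\mathcal C[j](u)=\int_I\frac{dv}{2\pi i}\,\frac{j(v)}{v-u}.
$$
Let $S_\pm$ be either $\epsilon(k_\pm)-U/2$ or $dk_\pm/du$, and let $j(v)=S_+(v+i0)-S_+(v-i0)$. In the first case $j=-D$. In both cases
$$
S_+(u-i)+S_-(u)=\mathcal C[j](u-i)-\mathcal C[j](u).\tag{23}
$$
Both sides have the same jumps on $I$ and $I+i$. On $\ell+i$, the points $k_+(u-i)$ and $k_-(u)+2i\kappa$ are the two preimages of $u-i$ on the line $\mathrm{Im}\,k=\kappa$. They are merely exchanged across the cut, so the left side has no jump there. The endpoint singularities are at most inverse square roots, and hence removable in the difference of the two sides.

Near the pole, with $x=k-i\kappa$, we have $\epsilon=-g/x+ig/2+O(x)$ and $u=g/(Ux^2)+1/x+\text{const}+O(x)$. The two preimages thus obey $1/x+1/x'\to-U/g$ as $u\to\infty$, and the left side of (23) tends to zero. Liouville's theorem proves (23).

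From now on $X^\pm(u)=X(u\pm i)$, and $\tilde X$ is the value of $X$ on the opposite side of $I$. We call $X$ regular if it continues holomorphically across $I$.

Since $0\le f\le\beta D$, Eq. (22) shows that $\ln\tau_s$ and $\ln\tau_c$ are small together with their derivatives. So $f$ vanishes at the ends of $I$ and has Hölder norm $O(z_\uparrow)$, and $F=\exp\mathcal C[f]=1+O(z_\uparrow)$. We claim that there is a function $q=1+O(\gamma)$, holomorphic off $I$ with $q(\infty)=1$, such that on the real axis
$$
\tau_s\,q=q^++\gamma Fq^-/F^- .\tag{24}
$$
One-cut representations of this kind are known from Ref. [4].

To construct $q$, put $\mathfrak c=\gamma Fq^-/(F^-q^+)$ and require
$$
\ln q(u)=\oint\frac{dv}{2\pi i}\,\frac{\ln(1+\mathfrak c(v))}{v-u},
$$
with the contour running clockwise around $I$ at distance $1/4$ and $u$ outside it. Only the shifted functions $q^\pm$ enter on the right, so this is a contraction for small $\gamma$. Its solution makes $\hat\tau=(1+\mathfrak c)q^+/q$ regular.

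To identify $\hat\tau$, put $G=F/(qq^+)$. Then $G^-+\gamma G=F^-\hat\tau/(q^-q^+)$ is regular. Define
$$
T_n(u)=\sum_{j=0}^n\gamma^jG\big(u+ij-i\tfrac{n+1}2\big),\qquad A_n(v)=\ln G\big(v+\tfrac{in}2\big)+\ln G\big(v-i-\tfrac{in}2\big).
$$
The inner cuts of $T_n$ cancel, so it is holomorphic and has no zeros for $|\mathrm{Im}\,u|<(n+1)/2$. Multiplying out gives
$$
T_n(v+\tfrac i2)\,T_n(v-\tfrac i2)=T_{n+1}T_{n-1}+\gamma^ne^{A_n}.
$$
Set $y_n=\ln T_n(v+\frac i2)+\ln T_n(v-\frac i2)-n\ln\gamma-A_n$. For $n=0$ we take $T_0$ from inside its strip and $A_0$ as the limit $n\downarrow0$. The jumps of $q$ then cancel, and $y_0=-f$.

For bounded $X$ holomorphic in $|\mathrm{Im}\,u|<1/2$ and continuous up to the edges, $s*[X(\cdot+\frac i2)+X(\cdot-\frac i2)]=X$. Applying this to $\ln T_n$ and $A_n$ gives (4). Applying it also to $\ln F^-$ and $\ln q^\pm$ gives $s*y_1+R*f+\frac12\ln\gamma=\ln\hat\tau$. For small $\gamma$, Eq. (22) is a contraction on bounded sets of complex sequences, so these $y_n$ are the real solution. Hence $\hat\tau=\tau_s$, which proves (24).

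The same construction applies to $\tau_c$, with $\delta$ and $Fe^{-\beta\mathcal C[D]}$ in place of $\gamma$ and $F$. It gives a function $r=1+O(\delta)$. Put $E(u)=z_\uparrow e^{-\beta\epsilon(k_+(u))}$ and $\Lambda=\gamma E^-r^-/F^-$, which is regular. By (23) and by (6), on either side of $I$,
$$
\tau_c\,r=r^++\Lambda\tilde EF,\qquad\tilde F\,(\tau_c+E\tau_s)=F\,(\tau_c+\tilde E\tau_s).\tag{25}
$$
We claim that (19) is solved by
$$
\mathfrak a=E\,\frac{r\,q^+}{q\,r^+},\qquad\mathfrak b=\gamma E\,\frac{W^-}{W},\qquad W=\frac{q\,r^++E\,r\,q^+}{F}.\tag{26}
$$
Substituting (24) and (25) gives
$$
\begin{aligned}
\tau_s\tau_cW&=q^+r^+(\tau_c+E\tau_s)/F+\gamma\tau_cr^+q^-/F^-+\Lambda E\tilde E\,\tau_sq^+,\\
\tau_s\tau_cF^-W^-&=\tau_sq^-r^++\tau_cE^-r^-q^++\Lambda q^-F(\tau_c+\tilde E\tau_s),\\
W+\gamma EW^-&=(q/F)\,(r^++\Lambda EF+E\tau_sr)=(q/F)\,(\tau_c+E\tau_s)\,\tilde r .
\end{aligned}\tag{27}
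$$
By (25), every term on the right of the first two lines is the same on both sides of $I$. So $W$ has no cut on $I$ or $I-i$, and it is holomorphic inside $u(C)$.

Now $1+\mathfrak a=W\cdot F/(qr^+)$, where the second factor is holomorphic outside $I\cup(I-i)$ and tends to $1$ at infinity. All factors are close to $1$. Cauchy's formula therefore gives the second equation of (19).

The third line of (27) shows that $(r/q)(1+\mathfrak b)=r\tilde r(\tau_c+E\tau_s)/(FW)$ is regular. Hence $\ln(r/q)=-\mathcal C[\ln(1+\mathfrak b_{\rm in})-\ln(1+\mathfrak b_{\rm out})]$, which gives the first equation of (19). Small solutions of (19) are unique by contraction, so (26) is the sum of the fugacity series.

To evaluate (20), shrink $u(C)$ onto $I$ and $I-i$. On $I$ we have $(1+\mathfrak a)(1+\mathfrak b)=(1+w)\,\tau_c\,\tilde r/r^+$. Near $I-i$ the only singular part of $\ln(1+\mathfrak a)$ is $-\ln r^+$. Thus (20) exceeds (7) by $1/2\pi$ times
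$$
\oint du\,\ln r(u)\,\big[k_+'(u-i)+k_-'(u)\big]-\int dk\,\ln r(u(k)+i),
$$
with a counterclockwise contour around $I$. Insert (23), where now $\mathcal C[j](u)=\int dk/[2\pi i(u(k)-u)]$. The unshifted term integrates to zero, since the integrand is $O(u^{-2})$ at infinity. The shifted term cancels the second integral by Cauchy's formula.

So $P$ equals (7) on a nonempty open set. Both are analytic, and (A) follows.

We now let $\beta\to\infty$ at fixed $\mu<U/2$ and $B>0$. Since $f\ge0$, comparison with the constant solution with $y_0=0$ gives $0\le s*y_1\le\ln(2\cosh\beta B)$. Since $f-\beta D\le0$, Eq. (22) gives $y_n'\ge-n\ln\delta$, and so $\ln\tau_c\to0$ uniformly. By (5) and (6), $\chi_\beta=-\beta^{-1}\ln w$ therefore solves (8) up to an error $O(B+1/\beta)$.

Write $\chi=\epsilon-\mu+X(u)$. The integral in (8) is $R*[\min(\chi_{\rm in},0)-\min(\chi_{\rm out},0)]$, which is a contraction in $X$ with constant $1/2$. So (8) has a unique solution, and $\chi_\beta=\chi+O(B+1/\beta)$. Also $P=-\Omega+O(B+1/\beta)$ directly from the definition of $P$. Letting $\beta\to\infty$ and then $B\to0$ in (7) gives the formula for $\Omega$. It extends to $\mu=U/2$ by continuity.

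Put $\chi^+=\max(\chi,0)$. Since $\int dk\,u'(k)\,Y(u(k))=0$ for any function $Y$, Eq. (8) becomes
$$
\chi=\epsilon_c-\mu-\int dk'\,u'(k')R(u-u(k'))\chi^+(k').
$$
Integrating over $k$ gives
$$
\Omega=e_0-\mu-\int dk\,\rho(k)\chi^+(k),\qquad2\pi\rho(k)=1+u'(k)\int dk'R(u(k)-u(k')).\tag{28}
$$
We need two inequalities, $\epsilon_c<U/2$ and $\rho>0$. Both follow from (23).

For either choice of $S_\pm$, put $\Xi=S_++R*j$ in the strip $-1<\mathrm{Im}\,u<0$ cut along $\ell$. The relation $R(x)+R(x-i)=K_1(x-i/2)$ and (23) give $\Xi(u-i)=-S_-(u)-(R*j)(u)$ for $0<\mathrm{Im}\,u<1$. Hence
$$
\Xi(v-i0)+\Xi(v-i+i0)=2i\,\mathrm{Im}\,S_+(v-i0),
$$
which vanishes on $I$. Since $\Xi$ grows at most like $|u|^{1/2}$, Cauchy's formula with the kernel $\pi/\sinh\pi(u'-u)$ applies. For $v$ inside $I$ it gives
$$
\Xi(v-i0)=-\int_{\mathbb R\setminus I}dv'\frac{\mathrm{Im}\,S_+(v')}{\sinh\pi(v'-v)}+\int_{u_0}^\infty dv'\frac{S_+(v'-\frac i2+i0)-S_+(v'-\frac i2-i0)}{2\cosh\pi(v'-v)} .\tag{29}
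$$

Take first $S_+=dk_+/du$. The second integral is negative, because $u'<0$ on the upper side of $\ell$ and $u'>0$ on the lower side. After integration by parts the first term is
$$
-\pi\int_{\mathbb R\setminus I}dv'\,\mathrm{Im}\,k_+(v')\,\frac{\cosh\pi(v'-v)}{\sinh^2\pi(v'-v)}<0 .
$$
So $2\pi\rho(k_{\rm out})=u'(k_{\rm out})\,\Xi(v-i0)>0$. Where $u'\ge0$, positivity of $\rho$ is clear from (28).

Now take $S_+=\epsilon(k_+)-U/2$, so that $\Xi(v-i0)=\epsilon_c(k_{\rm out})-U/2$. The function $\mathrm{Im}\,\epsilon(k_+(v'))$ has no zero on $\mathbb R\setminus I$. At a zero, $u$ and $\epsilon$ would both be real, and so would $\epsilon'$. In the open strip $\epsilon'$ is real only on $\mathrm{Re}\,k=0,\pi$. On these lines $\epsilon$ is imaginary, and it is nonzero because it starts from $0$ and $\epsilon'$ does not vanish there.

At an end of $I$, the curve $k_+(v')$ leaves the real axis vertically from an extremum $k_*$ of $u$. So $\mathrm{Im}\,\epsilon$ has the sign of $\epsilon'(k_*)$, which is nonzero because the zeros of $\epsilon'$ are simple. Since $D>0$, this sign is positive at $v_+$ and negative at $v_-$. Equation (29) therefore reads
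$$
U/2-\epsilon_c(k_{\rm out}(v))=\Gamma(v)>0 .
$$
By continuity this also holds at the ends of $I$. Moreover $\epsilon_c(k_{\rm in})=\epsilon_c(k_{\rm out})-D$.

Thus $\mu_-=\max\epsilon_c=U/2-\min\Gamma<U/2$. For $\mu_-\le\mu\le U/2$ the solution of (8) is $\chi=\epsilon_c-\mu$, and $\Omega=e_0-\mu$. For $\mu<\mu_-$ the function $\chi^+$ cannot vanish identically, and (28) gives $\Omega<e_0-\mu$. By particle-hole symmetry, the band is half filled exactly for $\mu_-\le\mu\le U-\mu_-$. This proves (9) and the formula for the gap.

For $U\to0$ we have $v_+=c_2/U+O(U)$ and $v_-=-c_1/U+O(U)$. Expanding (2) around $k=\pi$ gives, for $U\to0$ and $Ux\to0^+$,
$$
|\mathrm{Im}\,\epsilon(k_+(v_++x))|\simeq c_2\,\big(2Ux/|\epsilon'''(\pi)|\big)^{1/2},
$$
and similarly at $v_-$ with $c_1$ and $\epsilon'''(0)$. The pole structure of (2) gives the global bound $|\epsilon|=O(1+|Uu|^{1/2})$.

Replace $1/\sinh$ in (10) by twice the decaying exponential. This gives a lower bound, which is asymptotically exact far from the ends of $I$. The first integral becomes
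$$
C_+e^{-\pi(v_+-v)}+C_-e^{-\pi(v-v_-)},\qquad C_+\simeq\frac{c_2}\pi\sqrt{\frac{2U}{|\epsilon'''(\pi)|}},\quad C_-\simeq\frac{c_1}\pi\sqrt{\frac{2U}{|\epsilon'''(0)|}} .
$$
Its minimum, $2\sqrt{C_+C_-}\,e^{-\pi(v_+-v_-)/2}$, lies within a bounded distance of the center of $I$. The second integral in (10) is exponentially smaller. Indeed, $\epsilon'>c_2$ on the line $\mathrm{Im}\,k=\kappa$, so $u_0-v_+\ge\text{const}/U$. This proves (11).

As a check, insert the nearest-neighbor dispersion $\epsilon=-2\sin k$ and $g=\infty$. Then the half-line is absent, and $2\Gamma(0)=(16/U)\int_1^\infty dy\,\sqrt{y^2-1}/\sinh(2\pi y/U)$ is the known gap [19]. Equation (11) becomes $(8/\pi)\sqrt U\,e^{-2\pi/U}$.

To summarize, the Asymptotic Bethe Ansatz gives the exact bulk thermodynamics of the $1/\sinh$-Hubbard chain, and the half-filled chain has a charge gap for all $\kappa>0$ and $U>0$. Our proof does not cover the singular point $\kappa=0$, where the hopping is no longer summable. It also leaves open the finite-size spectrum at finite density, which would be needed to establish the critical exponents.

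---

[1] E. H. Lieb and F. Y. Wu, Phys. Rev. Lett. **20**, 1445 (1968); Physica A **321**, 1 (2003).

[2] M. Takahashi, Prog. Theor. Phys. **47**, 69 (1972).

[3] G. Jüttner, A. Klümper, and J. Suzuki, Nucl. Phys. B **522**, 471 (1998).

[4] A. Cavaglià, M. Cornagliotto, M. Mattelliano, and R. Tateo, arXiv:1501.04651.

[5] B. Sutherland, *Beautiful Models* (World Scientific, 2004).

[6] P.-A. Bares and F. Gebhard, arXiv:cond-mat/9406084; Europhys. Lett. **29**, 573 (1995).

[7] F. Gebhard and A. E. Ruckenstein, Phys. Rev. Lett. **68**, 244 (1992).

[8] F. Göhmann and V. Inozemtsev, Phys. Lett. A **214**, 161 (1996).

[9] V. I. Inozemtsev and R. Sasaki, arXiv:hep-th/0106130.

[10] V. I. Inozemtsev, Commun. Math. Phys. **148**, 359 (1992); arXiv:hep-th/0201001.

[11] O. A. Chalykh, J. Math. Phys. **41**, 5139 (2000). For matrix potentials see O. A. Chalykh, V. M. Goncharenko, and A. P. Veselov, J. Math. Phys. **40**, 5341 (1999).

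[12] T. Ishiyama, K. Fujimoto, and T. Sasamoto, arXiv:2602.21541.

[13] G. Kato and M. Wadati, arXiv:cond-mat/0212323; I. Kostov, D. Serban, and D.-L. Vu, arXiv:1805.02591.

[14] D. Ueltschi, Moscow Math. J. **4**, 511 (2004). The loop expansion goes back to Ginibre, and the criterion to Kotecký and Preiss.

[15] M. Cassandro and E. Olivieri, Commun. Math. Phys. **80**, 255 (1981).

[16] *Statistical Mechanics of One-Dimensional Long Range Quantum Systems: Complex Time Evolution and Transfer Operators*, arXiv:2612.13803.

[17] H. Araki, Commun. Math. Phys. **44**, 1 (1975); O. Bratteli and D. W. Robinson, *Operator Algebras and Quantum Statistical Mechanics 2*, Theorem 6.2.47.

[18] *The string hypothesis for the XXZ chain*, arXiv:2612.46352.

[19] A. A. Ovchinnikov, Sov. Phys. JETP **30**, 1160 (1970).
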